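# Solitary waves and steady shocks in the high-energy limit of Lennard-Jones crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existence theory for traveling waves in atomic chains has had no counterpart for three-dimensional crystals with realistic pair potentials. We prove that every Bravais crystal with Lennard-Jones-type interactions carries plane solitary waves in every direction, for all large and almost all supersonic speeds. In almost every direction and for each large speed we also construct infinitely many solitary waves as well as an exact steady shock, which runs into the resting crystal and leaves it compressed and agitated. The main tool is a rescaling that reduces each atomic collision to a two-body ODE.

*Keywords*: lattice waves, Lennard-Jones crystals, steady shocks, high-energy limit

## 1 Introduction

Simulations of crystals exhibit two kinds of planar structures that travel without changing their shape, namely solitary waves [BP79] and steady shocks [HS79]. We ask whether such structures exist as exact solutions to Newton's equations

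$$\ddot y_k=\sum_{z\in\Lambda\setminus\{0\}}\nabla\Phi(y_{k+z}-y_k),\qquad k\in\Lambda, \tag{1}$$

where $\Lambda\subset\mathbb R^d$ is a Bravais lattice, $y_k\in\mathbb R^d$ is the position of atom $k$, and $\Phi(y)=\phi(|y|)$ is a pair potential. A plane wave with unit normal $n$ and speed $c=\sqrt\sigma$ has the form

$$y_k(t)=k+U(n\cdot k-ct).$$

We write $V=U'$, $h_z=n\cdot z$ and $\Lambda_+=\{z\in\Lambda: h_z>0\}$, and set

$$(A_zV)(x)=\int_x^{x+h_z}V,\qquad (A_z^*F)(x)=\int_{x-h_z}^xF,\qquad R_z=z+A_zV .$$

Thus $R_z$ is the profile of the distance vector $y_{k+z}-y_k$. The problem is to solve

$$\sigma V=\sum_{z\in\Lambda_+}A_z^*F_z,\qquad F_z=\nabla\Phi(R_z)-\nabla\Phi(z). \tag{2}$$

The derivative of (2) is (1), since the terms with $h_z=0$ cancel in pairs.

Much is known for chains. Solitary waves have been obtained by constrained optimization [FW94] and as mountain passes [SW97], and forces of infinite range are treated in [IP24, HMM26]. For singular potentials and large speeds the waves approach those of the hard-sphere model [FM02, Tre04, HM15]. Shocks in chains, in contrast, typically spread linearly in time [HS78, VDO91]. Steady fronts are known for forces with an inflection point [HR10] and for piecewise linear forces [TV10].

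For $d\ge2$ the profile is vector-valued and the energy is not convex. Friesecke and Matthies [FM03] found longitudinal waves along an axis of a planar spring lattice, where symmetry makes the problem scalar. Chen and Herrmann [CH18] allow general directions in planar lattices, but only small amplitudes and near-sonic speeds. The recent papers [CKBR26, Yam26] also concern two-dimensional Fermi–Pasta–Ulam lattices. To our knowledge, there is no existence result for solitary waves in a general direction of a three-dimensional crystal, and none for steady shocks in any Lennard-Jones system.

### 1.1 The high-energy limit

We work under the following standing assumption.

**Assumption 1** (pair potential). *We have $d\ge2$ and $\phi\in C^2(0,\infty)$. There are $m>0$ and $q>d$ such that, for $j=0,1,2$,*

$$\phi^{(j)}(r)=(1+o(1))\,\frac{d^j}{dr^j}r^{-m}\quad(r\to0),\qquad \phi^{(j)}(r)=O(r^{-q-j})\quad(r\to\infty).$$

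For $d=3$ this covers the full Lennard-Jones potential $r^{-12}-r^{-6}$ and the screened Coulomb potential $e^{-r}/r$, on any Bravais lattice.

**Definition 2** (waves). A *wave* is a bounded $C^1$-solution $V$ to (2) with $\inf_{z,x}|R_z(x)|/|z|>0$. It is *solitary* if $0\ne V\in L^2$. It is a *steady shock* if $V(x)\to0$ as $x\to+\infty$ and if, for some $\kappa>0$, the mean values over all sufficiently long subintervals of $(-\infty,0]$ satisfy

$$\kappa\le 1+n\cdot\langle V\rangle\le\tfrac12,\qquad \big\langle|V-\langle V\rangle|^2\big\rangle\ge\kappa. \tag{3}$$

The mean deformation gradient is $\mathrm{Id}+\langle V\rangle\otimes n$ and the atomic velocity is $-cV$. So (3) says that behind the front the density is at least doubled and the velocities fluctuate with variance of order $c^2$.

For $c\to\infty$ we expect free flights interrupted by elastic collisions of point particles. To describe such a motion, let $I\subset\mathbb Z$ be an interval, choose $z_i\in\Lambda_+$ for $i\in I$, and put $h_i=h_{z_i}$. Given impulses $p_i\in\mathbb R^d$ and overlaps $t_i>0$, the latter for $i,i+1\in I$, we define

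$$V_0=-\sum_{i\in I}p_i\mathbf 1_{J_i},\qquad J_i=[a_i,b_i],\qquad b_i=a_i+h_i,\qquad a_{i+1}=b_i-t_i. \tag{4}$$

Quantities with an index outside their range are read as zero. We call these data a *pattern* if

$$H_i(p,t):=\big(h_ip_i+t_{i-1}p_{i-1}+t_ip_{i+1}-z_i,\ \ p_i\cdot p_{i+1}\big)=0, \tag{5}$$

where the second component is omitted if $i+1\notin I$. If only consecutive intervals meet, (5) gives

$$z_i+A_{z_i}V_0(a_i+s)=|s|\,p_i+s\,(p_{i-1}-p_{i+1}) \tag{6}$$

for small $s$. Hence atoms whose labels differ by $z_i$ collide at the phase $a_i$, and they do so elastically.

**Definition 3** (regular patterns). A pattern is *$K$-regular*, with $K\ge1$, if:

1. $|z_i|$ and $|p_i|$ are at most $K$, while $|p_i|$, $h_i-t_{i-1}-t_i$ and all overlaps are at least $1/K$.
2. The derivative of $H$ with respect to $(p,t)$ has an inverse of norm at most $K$ in $\ell^\infty$.
3. For all $z\in\Lambda_+$ and $x\in\mathbb R$,
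$$|z+A_zV_0(x)|\ge K^{-1}|z|\min\big\{1,\ \mathrm{dist}(x,\{a_i:z_i=z\})\big\}.$$

### 1.2 Statement of the results

**Main results.** *Under Assumption 1 the following holds.*

1. *For every direction $n$, every primitive $e\in\Lambda_+$ and every large $c$ there is a solitary wave that displaces each atom by $e+o(1)$ as $c\to\infty$.*
2. *If $d\ge3$, then for almost every $n$ and every large $c$ there exist a steady shock and infinitely many solitary waves.*
3. *If $m\ge2$, then for every $n$ there is a solitary wave at almost every supersonic speed.*

The precise statements are Theorems 7, 10 and 11.

Our starting point is the tip scaling of Herrmann and Matthies [HM15]. They observed that the nonlocal equation for a chain turns into an ODE if one magnifies the profile where it approaches the singularity, and they controlled the error by a Gronwall estimate with integrable weight. They used this to describe waves already known to exist. We use a vector-valued version to construct waves, uniformly in the number of collisions.

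The patterns with one collision per period are plane arrays of the collision sequences of Silsbee [Sil57]. The principle that nondegenerate collision chains are shadowed by true orbits is known from celestial mechanics [BM00]. Patterns with several collisions have no analogue in one dimension, because (5) requires consecutive impulses to be orthogonal.

In §2 we study the tip scaling and show that regular patterns give rise to waves. In §3 we construct such patterns and prove the main results.

### 1.3 Preliminaries

Set $\Phi_z(r)=\Phi(z+r)-\Phi(z)-\nabla\Phi(z)\cdot r$. If $|z+r|\ge\kappa|z|$, then

$$|\nabla\Phi_z(r)|\le C_\kappa|z|^{-q-2}|r|,\qquad |\Phi_z(r)|\le C_\kappa|z|^{-q-2}|r|^2. \tag{7}$$

This follows from Taylor's formula for $|r|\le|z|/2$, and from the decay of $\Phi$ and $\nabla\Phi$ otherwise. The operators $A_z$ and $A_z^*$ have norm at most $|z|$ on each $L^p$. All lattice sums below are therefore dominated by a multiple of $\sum|z|^{-q}<\infty$. We also note that (2) is invariant under translations and under $V(x)\mapsto V(-x)$.

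## 2 Main result on the tip scaling

### 2.1 Rescaling of a single collision

A collision takes place on the length scale $\varepsilon=\sigma^{-1/m}$, and the limit problem on this scale is

$$S''=2m\,S/|S|^{m+2}. \tag{8}$$

For head-on collisions this is the ODE from [HM15], up to an affine change of variables. We also need oblique collisions.

**Lemma 4** (solutions to the limit problem). *For $p\ne0$ and $u\perp p$ there is a solution $S=S_{p,u}$ to (8) with $S'(\pm\infty)=u\pm p$. Its data $S(0)$, $S'(0)$ depend continuously on $(p,u)$, and $|S(y)|\ge\kappa(1+|y|)$ holds with $\kappa>0$ locally uniformly in $(p,u)$.*

*Proof.* Let $a=|p+u|$ and $\beta\in[0,1)$. We solve (8) with

$$S(0)=r\,p/|p|,\qquad S'(0)=a\beta\,u/|u|,\qquad 4r^{-m}=a^2(1-\beta^2),$$

taking $\beta=0$ and $S'(0)=0$ if $u=0$. Then $|S'|^2+4|S|^{-m}=a^2$, and

$$(|S|^2)''=2|S'|^2+4m|S|^{-m}\ge\min\{2,m\}\,a^2 .$$

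This yields the lower bound, and hence limits $S'(\pm\infty)$ of length $a$. By conservation of angular momentum, the polar angle swept out for $y\ge0$ is

$$\vartheta(\beta)=\int_1^\infty\frac{d\lambda}{\lambda^2\sqrt{\beta^{-2}(1-\lambda^{-m})+\lambda^{-m}-\lambda^{-2}}}.$$

This function is continuous and increases strictly from $0$ to $\pi/2$. We choose $\beta$ with $\tan\vartheta(\beta)=|u|/|p|$ and obtain $S'(+\infty)=u+p$. Reflection symmetry gives $S'(-\infty)=u-p$. The data are continuous at $u=0$ too, because $\beta\to0$ there. ∎

Fix $\rho,r_0>0$. Using a smooth radial cutoff we split $\Phi=\Phi^{\rm s}+\Phi^{\rm r}$, where the singular part $\Phi^{\rm s}$ vanishes for $|y|\ge r_0$ and the regular part $\Phi^{\rm r}$ vanishes near $0$. On $[-\rho,\rho]$ we consider

$$T''=2G+g'',\qquad G=-\sigma^{-1}\nabla\Phi^{\rm s}(T),\qquad T(0)=\varepsilon S_{p,u}(0),\quad T'(0)=S_{p,u}'(0). \tag{9}$$

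**Lemma 5** (convergence under the tip scaling). *Let $\sigma\to\infty$ and $\|g\|_{C^2}\to0$. Then, locally uniformly in $(p,u)$, the solution to (9) exists on $[-\rho,\rho]$ and satisfies $|T(s)|\ge\kappa(\varepsilon+|s|)$ as well as*

$$\int|G|\le C,\quad \int|s||G|\,ds\to0,\quad \int G\to p,\quad T'(\pm\rho)\to u\pm p,\quad T(\pm\rho)\to\rho\,(p\pm u).$$

*Proof.* The function $\Phi^\varepsilon(y)=\varepsilon^m\Phi^{\rm s}(\varepsilon y)$ satisfies $|D^j\Phi^\varepsilon(y)|\le C|y|^{-m-j}$ for $j=1,2$. Its gradient converges to that of $\Phi^0(y)=|y|^{-m}$ locally uniformly in $y\neq0$.

Put $E(y)=T(\varepsilon y)/\varepsilon-S(y)$, so that $E(0)=E'(0)=0$. As long as $|E|\le|S|/2$, we have

$$|E''|\le\frac{C|E|}{(1+|y|)^{m+2}}+\omega,\qquad \omega=2|\nabla\Phi^\varepsilon(S)-\nabla\Phi^0(S)|+\varepsilon|g''(\varepsilon y)|.$$

The integral of $\omega$ over $|y|\le\rho/\varepsilon$ tends to zero, because the first term is dominated by $C(1+|y|)^{-m-1}$. Now $|E(y)|$ is at most $|y|$ times the supremum of $|E'|$ between $0$ and $y$, and $|y|(1+|y|)^{-m-2}$ is integrable. Gronwall's lemma therefore gives

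$$\sup|E'|+\int|E''|\le C\int\omega\to0 .$$

In particular $|E|\le|S|/2$ persists on the whole interval, and $2G-\varepsilon^{-1}S''(\cdot/\varepsilon)\to0$ in $L^1(-\rho,\rho)$. The claims follow from Lemma 4 and $|S''(y)|\le C(1+|y|)^{-m-1}$. ∎

### 2.2 From patterns to waves

The essential feature of the next result is that $c_0$ does not depend on the number of collisions.

**Theorem 6** (shadowing of regular patterns). *For $K\ge1$ and $\delta>0$ there is $c_0=c_0(\Lambda,\phi,K,\delta)$ with the following property. For every $n$, every $K$-regular pattern with $a_1=0$ and $I=\{1,\dots,N\}$ or $I=\mathbb N$, and every $c\ge c_0$, there exist a wave $V$ and a piecewise affine homeomorphism $\psi$ of $\mathbb R$ with*

$$\psi(0)=0,\qquad|\psi'-1|\le\delta,\qquad \sup_x\int_x^{x+1}|V-V_0\circ\psi|\le\delta,\qquad \lim_{x\to-\infty}V(x)=0 .$$

*If $N$ is finite, then $\|V-V_0\circ\psi\|_1\le\delta N$.*

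*Proof.* It suffices to prove the estimates for small $\delta\le1/(4K)$ and with $C\delta$ in place of $\delta$. Constants $C$ depend only on $\Lambda,\phi,K$, and $o(1)$ refers to $\sigma\to\infty$ and is uniform in all other data. We denote the given pattern by $(p^0,t^0)$ and fix

$$\rho=\frac1{4K},\qquad r_0=\frac{\rho}{5K}\min\Big\{1,\min_{z\in\Lambda\setminus\{0\}}|z|\Big\}.$$

*Ansatz.* Let $\mathcal X$ be the set of all $(p,t,u,W)$, with $u_i\in\mathbb R^d$ and $W\in C^1(\mathbb R,\mathbb R^d)$, such that

$$|p_i-p_i^0|,\ |t_i-t_i^0|\le\delta,\qquad |u_i|\le3K,\qquad \|W\|_\infty,\ \|W'\|_\infty,\ \mathrm{Lip}(W')\le\sigma^{-1/2}.$$

This set is convex. It is compact for coordinatewise convergence of $(p,t,u)$ and $C^1_{\rm loc}$-convergence of $W$.

For an element of $\mathcal X$, define $J_i=[a_i,b_i]$ by (4) with $a_1=0$, and let $u_i^\perp$ be the component of $u_i$ orthogonal to $p_i$. Let $T_i$, $G_i$ solve (9) with parameters $(p_i,u_i^\perp)$ and with $g_i(s)=A_{z_i}W(a_i+s)$. We set

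$$V=W+\sum_iV_i,\qquad V_i=-\int_{-\rho}^{\rho}G_i(s)\,\mathbf 1_{J_i+s}\,ds,\qquad R_z=z+A_zV.$$

By Lemma 5, $|V|\le C$ and $\|V_i+p_i\mathbf 1_{J_i}\|_1=o(1)$. Moreover $|T_i(\pm\rho)|>r_0$, so $G_i$ vanishes near $\pm\rho$ and $V\in C^1$.

*Absence of further collisions.* Let $\psi$ send the points $a_i,b_i$ to their counterparts in the given pattern, be affine in between, and have slope one outside. Then

$$|\psi'-1|\le C\delta,\qquad\sup_x\int_x^{x+1}|V-V_0\circ\psi|\le C\delta+o(1). \tag{10}$$

Hence $|A_zV(x)-A_zV_0(\psi(x))|\le(C\delta+o(1))|z|$. For small $\delta$ and large $\sigma$, the third regularity condition yields

$$|R_z(x)|\ge\frac{\rho|z|}{4K}>r_0\quad\text{unless $z=z_i$ and $|x-a_i|<\rho$ for some $i$.} \tag{11}$$

*The regular forces.* Put $f_z=\nabla\Phi^{\rm r}_z(A_zV)$ and

$$\mathcal W=\frac1\sigma\sum_zA_z^*f_z,\qquad \Theta(x)=\frac1\sigma\sum_z\Big(\int_{x-h_z}^xf_z(y)\cdot V(y+h_z)\,dy-\Phi_z^{\rm r}\big(A_zV(x)\big)\Big).$$

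The bounds (7) apply to $\Phi^{\rm r}_z$ at $r=A_zV$, and $|f_z'|\le C|z|^{-q-2}$. For $|z|>K$ this follows from (11), and for $|z|\le K$ from the boundedness of $D^2\Phi^{\rm r}$. Consequently

$$|\mathcal W|+|\mathcal W'|+|\mathcal W''|+|\Theta|\le C/\sigma,\qquad |\mathcal W|\le\sigma^{-1}k*|V|, \tag{12}$$

where $k(x)=C\sum_z|z|^{-q-2}(h_z-|x|)_+$ satisfies $\|k\|_1\le C$. Differentiation shows that $\Theta$ is the energy flux of the regular forces:

$$\Theta'=V\cdot\mathcal W'. \tag{13}$$

*Matching at the collisions.* Let

$$\hat p_i=\int G_i,\qquad M_i=\int sG_i\,ds,\qquad \hat u_i=\tfrac12\big((T_i-g_i)'(\rho)+(T_i-g_i)'(-\rho)\big).$$

Lemma 5 gives $\hat p_i=p_i+o(1)$, $M_i=o(1)$ and $\hat u_i=u_i^\perp+o(1)$.

For $|s|,|s'|\le\rho$, the intersection of $J_i+s$ and $J_j+s'$ has length $t_{i-1}-s+s'$, $h_i-|s-s'|$ and $t_i+s-s'$ for $j=i-1$, $i$ and $i+1$, respectively. For all other $j$ it has length zero. Therefore

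$$\begin{aligned}R_{z_i}(a_i+s)={}&z_i-h_i\hat p_i-(t_{i-1}-s)\hat p_{i-1}-(t_i+s)\hat p_{i+1}\\&+M_{i+1}-M_{i-1}+\int|s-s'|\,G_i(s')\,ds'+g_i(s).\end{aligned}$$

The second derivative of this function is $T_i''$, so $R_{z_i}(a_i+s)-T_i(s)$ is affine in $s$. Averaging its derivative over $s=\pm\rho$, we find its slope

$$d_i=\hat p_{i-1}-\hat p_{i+1}-\hat u_i. \tag{14}$$

We must make these affine functions vanish. To prevent energy errors from accumulating along the pattern, we introduce

$$E_i=\Theta(a_i)-\tfrac12|W(a_i)|^2+\int\Big(\sum_{j\le i}V_j-\mathbf 1_{(-\infty,a_i)}\sum_jV_j\Big)\cdot W' .$$

The integrand is supported within distance $C$ of $a_i$, so $E_i=o(1)$ uniformly in $i$. It follows that

$$\hat H_i:=\big(T_i(0)-R_{z_i}(a_i),\ \ \hat p_i\cdot\hat p_{i+1}+E_i\big)=H_i(p,t)+o(1),$$

where the second component is again omitted for $i=N$.

*Fixed point.* With $L=DH(p^0,t^0)$ we consider the map

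$$(p,t)\mapsto(p,t)-L^{-1}\hat H,\qquad u_i\mapsto u_i^\perp+d_i,\qquad W\mapsto\mathcal W.$$

Since $H$ is quadratic, the new $(p,t)$ lies within $C\delta^2+o(1)$ of $(p^0,t^0)$. The new $u_i$ is $p_{i-1}-p_{i+1}+o(1)$. Together with (12), this shows that $\mathcal X$ is mapped into itself.

The map is continuous. For $\mathcal W$ and $\Theta$ this follows by dominated convergence. The banded operator $L$ is injective and coordinatewise continuous on the balls of $\ell^\infty$, which are compact in this topology, so $L^{-1}$ is coordinatewise continuous on bounded sets. The Schauder–Tychonoff theorem now provides a point with

$$\hat H=0,\qquad d_i\in\mathbb Rp_i,\qquad W=\mathcal W .$$

*Decay.* For $\sigma>2\|k\|_1$, iteration of (12) gives

$$|W|\le\sum_{l\ge1}\sigma^{-l}k^{*l}*\sum_i|V_i| .$$

Thus $W$, $V$ and $\Theta$ tend to zero at $-\infty$. For finite $N$ they also tend to zero at $+\infty$, and $\|W\|_1\le CN/\sigma$.

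*Energy balance.* It remains to show that $d_i=0$. We have $(T_i-g_i)'(\pm\rho)=\hat u_i\pm\hat p_i$. Also $\int G_i\cdot T_i'=0$, because $\Phi^{\rm s}(T_i(\pm\rho))=0$. Multiplying $(T_i-g_i)''=2G_i$ by $(T_i-g_i)'$ and integrating, we get

$$\hat p_i\cdot\hat u_i=-\int G_i\cdot g_i'=\int V_i\cdot W' .$$

By (13), the function $\Theta-\frac12|W|^2$ has derivative $\sum_jV_j\cdot W'$, and it vanishes at $-\infty$. Hence $E_i=\sum_{j\le i}\int V_j\cdot W'$, and $\hat H=0$ implies

$$\hat p_i\cdot\hat p_{i+1}=-\sum_{j\le i}\hat p_j\cdot\hat u_j .$$

This identity is trivial for $i=0$. For finite $N$ it also holds at $i=N$, because $\Theta-\frac12|W|^2$ vanishes at $+\infty$. Taking differences and using (14), we find $d_i\cdot\hat p_i=0$. Since $d_i\in\mathbb Rp_i$ and $p_i\cdot\hat p_i>0$, we conclude that $d_i=0$.

We have shown that $R_{z_i}(a_i+\cdot)=T_i$ on $[-\rho,\rho]$. In view of (11), this means $\sigma\sum_iV_i=\sum_zA_z^*\nabla\Phi^{\rm s}(R_z)$. Adding $\sigma W=\sigma\mathcal W$ gives (2). The lower bound in Definition 2 follows from (11) and Lemma 5. The remaining estimates follow from (10) and the $L^1$-bounds for $V_i+p_i\mathbf 1_{J_i}$ and $W$. ∎

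## 3 Existence of solitary waves and shocks

### 3.1 Waves with a single collision

**Theorem 7** (solitary waves in every direction). *Let $e\in\Lambda$ be primitive and $\delta>0$. There is $c_0$ such that, for all $n$ with $h=n\cdot e\ge\delta$ and all $c\ge c_0$, there exists a solitary wave with*

$$\big\|V+h^{-1}e\,\mathbf 1_{[0,h]}\big\|_1\le\delta .$$

*In particular, the number of solitary waves with given $n$ and $c$, counted modulo translations, tends to infinity as $c\to\infty$, uniformly in $n$.*

*Proof.* Take $N=1$, $z_1=e$ and $p_1=e/h$. The first two regularity conditions are immediate. We have $|e+A_eV_0(x)|=|e|\min\{|x|/h,1\}$. For any other $z\in\Lambda_+$, the function $z+A_zV_0$ takes values in $z-[0,1]e$. Since $e$ is primitive, this segment has distance at least $\kappa|z|$ from the origin, with $\kappa=\kappa(\Lambda,e)>0$. Thus Theorem 6 applies.

The total displacement $-\int V$ is close to $e$, so it distinguishes the waves that belong to different $e$. Every half-space contains infinitely many primitive vectors, and the uniformity in $n$ follows from the compactness of the sphere. ∎

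### 3.2 Chains of collisions

Now let $d\ge3$ and fix a unit vector $n_0$. Choose orthonormal vectors $e_1,e_2,e_3$ with $e_1+e_2+e_3=\sqrt3\,n_0$. For small $\eta>0$ we use primitive lattice vectors with

$$\Big|z_j-e_j-\frac\eta2\sum_{l\ne j}e_l\Big|\le\eta^2,\qquad j=1,2,3. \tag{15}$$

Such vectors exist in $\Lambda/\lambda$ for large $\lambda$, because the proportion of primitive vectors in a dilated ball tends to $1/\zeta(d)$. A common dilation of $\Lambda$ and all $z_i,h_i,t_i$ preserves (5) and changes only the value of $K$. In this subsection we may therefore assume $\lambda=1$.

For the moment we treat $h=(h_1,h_2,h_3)$ as a free parameter in $Q=(\frac14,1)^3$. This cube contains $h(n)=(n\cdot z_j)_j$ for all $n$ near $n_0$. We extend $z_i$ and $h_i$ with period three, and let $I\subset\mathbb Z$ be any finite or infinite interval with at least three elements. All $O$-terms below are uniform in $I$, $i$, $h$ and the choice in (15).

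**Lemma 8** (solutions to the collision equations). *For small $\eta$, equation (5) has a solution with*

$$p_i=\frac{z_i}{h_i}+O(\eta),\qquad t_i=\eta\,\tau_i+O(\eta^2),\qquad \frac1{\tau_i}=\frac1{h_i}+\frac1{h_{i+1}} .$$

*It is analytic in $h$ and unique in an $\ell^\infty$-ball whose radius is independent of $\eta$. It satisfies the first two regularity conditions uniformly in $I$.*

*Proof.* With $e_i$ in place of $z_i$, a solution is $p_i=e_i/h_i$, $t=0$. In the linearized system we eliminate the variations of $p$ by means of the first component of (5). Any three consecutive $p_i$ are orthogonal, so what remains is a diagonal system for the variations of $t$, with entries $-(h_i+h_{i+1})/(h_ih_{i+1})^2$. The analytic implicit function theorem therefore applies in $\ell^\infty$ with uniform constants. The expansion of $t_i$ follows from

$$0=h_ih_{i+1}\,p_i\cdot p_{i+1}=z_i\cdot z_{i+1}-t_i/\tau_i+O(\eta^2)$$

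and $z_i\cdot z_{i+1}=\eta+O(\eta^2)$. ∎

The atoms travel over many lattice cells, so we still have to exclude unintended collisions.

**Lemma 9** (regularity for almost all directions). *Let $\eta$ be small. For almost every $n$ near $n_0$ there is $K$ such that the patterns from Lemma 8 with $h=h(n)$ are $K$-regular for all $I$.*

*Proof.* *The height function.* Let $U_0'=V_0$, and let $\nu$ be the linear form on $\mathrm{span}\{z_1,z_2,z_3\}$ with $\nu(z_j)=h_j$. We set

$$\gamma(x)=x+\nu(U_0(x)).$$

For $h=h(n)$ this is the normal coordinate of an atom in the moving frame. Since $U_0(a_i)-U_0(b_i)=z_i$, we have $\gamma(a_i)=\gamma(b_i)=:\gamma_i$. On the overlap $[a_{i+1},b_i]$ the slope of $\gamma$ is $-1+O(\eta)$, whence

$$\gamma_{i+1}-\gamma_i=t_i\,(1+O(\eta))>0. \tag{16}$$

On the part of $J_i$ that meets no other interval, $\gamma$ is therefore affine and increasing. Outside the intervals it has slope one.

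Let $\bar a_i$ be the point in the closure of this free part of $J_i$ with $\gamma(\bar a_i)=\gamma_i$. It equals $a_i$ for the first index of $I$ and $b_i$ for the last. Put

$$w_i^+=U_0(\bar a_i)-U_0(b_i),\qquad w_i^-=U_0(a_i)-U_0(\bar a_i)=z_i-w_i^+ .$$

A level $(1-\mu)\gamma_i+\mu\gamma_{i+1}$ with $0<\mu<1$ is attained exactly three times, once in each of $[\bar a_i,a_{i+1}]$, $[a_{i+1},b_i]$ and $[b_i,\bar a_{i+1}]$. Since $U_0$ is affine on these intervals, the three differences $U_0(x)-U_0(x')$ with $x<x'$ are

$$(1-\mu)w_i^+,\qquad \mu w_{i+1}^-,\qquad(1-\mu)w_i^++\mu w_{i+1}^- .$$

They lie on the sides of the triangle $\Delta_i$ with vertices $0,w_i^+,w_{i+1}^-$. The level $\gamma_i$ is attained only at $a_i,\bar a_i,b_i$, and all remaining levels are attained once.

For $h=h(n)$, the equation $z+A_zV_0(x)=0$ implies $U_0(x)-U_0(x')=z$ and $\gamma(x)=\gamma(x')$ with $x'=x+h_z$. An unintended collision thus requires a lattice point on some $\partial\Delta_i$ other than the *fixed vertices*. These are $0$, the vertex $w_i^+=z_i$ for the first index, and the vertex $w_i^-=z_i$ for the last. We call $h$ *exceptional* if such a lattice point exists for some $I$ and $i$.

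*The exceptional set is null.* There are countably many choices of $I$, of a side, and of a lattice point $y$. The condition that $y$ lies on the line through that side is analytic in $h$, so it holds either on a null set or on all of $Q$. It suffices to exclude the second alternative when $y$ lies on the side for some $h$ and is not a fixed vertex.

For an inner index $i$, let $\theta_i=(b_i-\bar a_i)/h_i$. By (16),

$$\theta_i=\frac{\tau_i}{\tau_{i-1}+\tau_i}+O(\eta).$$

From $w_i^+=\theta_ih_ip_i+t_ip_{i+1}$ and (5) we obtain $w_i^+=\theta_iz_i+r_i$ and $w_i^-=(1-\theta_i)z_i-r_i$, where

$$r_i=(1-\theta_i)t_ip_{i+1}-\theta_it_{i-1}p_{i-1}=\frac{\eta\,\tau_{i-1}\tau_i}{\tau_{i-1}+\tau_i}\Big(\frac{z_{i+1}}{h_{i+1}}-\frac{z_{i-1}}{h_{i-1}}\Big)+O(\eta^2).$$

There are four types of sides.

(a) The sides $[0,z_i]$ for the first and last index contain no further lattice point, since $z_i$ is primitive.

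(b) Consider $[0,w_i^\pm]$ with $i$ inner. In the basis $z_{i-1},z_i,z_{i+1}$, the ratio of the last to the first coordinate of $w_i^\pm$ is $-h_{i-1}/h_{i+1}+O(\eta)$. This is not constant on $Q$, so only $0$ lies on all these lines.

(c) Consider $[w_i^+,w_{i+1}^-]$ with $i$ the first index. The line passes through $z_i$ and has the non-constant direction $(1-\theta_{i+1})z_{i+1}-z_i+O(\eta)$. So only $z_i$ lies on all these lines. The case in which $i+1$ is the last index is symmetric.

(d) Consider $[w_i^+,w_{i+1}^-]$ with both indices inner. Let $\alpha,\beta$ be the coordinates of $y$ along $z_i,z_{i+1}$; they are bounded by $2$. If $y$ lies on the line, then $\alpha/\theta_i+\beta/(1-\theta_{i+1})=1+O(\eta)$, that is,

$$\alpha+\beta+\alpha\,\frac{\tau_{i-1}}{\tau_i}+\beta\,\frac{\tau_{i+1}}{\tau_i}=1+O(\eta).$$

The map $(1/h_j)_j\mapsto(1/\tau_j)_j$ is a linear isomorphism of $\mathbb R^3$. The two quotients therefore fill an open subset of the plane, which is independent of $\eta$. Validity on all of $Q$ would force $\alpha,\beta=O(\eta)$ and $\alpha+\beta=1+O(\eta)$, a contradiction.

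Hence the exceptional set is null. Multiplying $h$ by a positive number multiplies $t$ and divides $p$ by this number, and so leaves the triangles unchanged. Since $n\mapsto h(n)$ is a linear surjection $\mathbb R^d\to\mathbb R^3$, almost every unit vector $n$ near $n_0$ is non-exceptional. We fix such an $n$.

*Uniformity in $I$.* By (16) and the boundedness of $V_0$,

$$|z+A_zV_0(x)|\ge\gamma(x+h_z)-\gamma(x)\ge\kappa h_z-C,\qquad |z+A_zV_0(x)|\ge|z|-Ch_z .$$

Together these imply the third regularity condition for all but finitely many $z$. For $z=z_i$ and $x$ in a fixed small neighborhood of $a_i$, it follows from (6) and $p_i\perp p_{i\pm1}$.

Suppose it fails elsewhere. Then there are $z\in\Lambda_+$, intervals $I_l$ and points $x_l$ outside these neighborhoods such that $z+A_zV_0(x_l)\to0$ for the corresponding patterns. The $x_l$ stay within bounded distance of the supports. After shifting indices by multiples of three, translating, and passing to a subsequence, both $x_l$ and $I_l$ converge. By the uniqueness in Lemma 8, the patterns converge coordinatewise to the pattern of the limit interval. This pattern has an unintended collision, contrary to the choice of $n$. ∎

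### 3.3 Bound states and steady shocks

**Theorem 10** (steady shocks and infinite multiplicity). *Let $d\ge3$. For almost every unit vector $n$ there is $c_0$ such that for every $c\ge c_0$ there exist*

1. *solitary waves $V^{(N)}\in L^1$, $N\ge3$, with $\|V^{(N)}\|_1\ge\kappa N$ for some $\kappa>0$, and*
2. *a steady shock.*

*Proof.* Finitely many neighborhoods as in Lemma 9 cover the sphere. For almost every $n$, Theorem 6 therefore applies with one common $c_0$ to $I=\{1,\dots,N\}$ for all $N\ge3$ and to $I=\mathbb N$.

For each $i$ we have $V_0=-p_i$ on an interval of length at least $1/K$. Thus $\|V_0\|_1\ge N/K^2$, and the first claim follows by choosing $\delta$ small.

Now let $I=\mathbb N$. By (16) and Lemma 8, the mean of $\gamma'=1+n\cdot V_0$ over any long subinterval of $[0,\infty)$ lies between $\eta/C$ and $C\eta$. Here $C$ is independent of $\eta$, so we may assume $C\eta\le\frac14$. Orthogonality gives $|p_i-p_{i+1}|\ge1/K$. Hence the mean of $|V_0-v|$ over such an interval has a positive lower bound that is independent of $v\in\mathbb R^d$.

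For small $\delta$, Theorem 6 transfers both properties to $V$, with slightly weaker constants. The Cauchy–Schwarz inequality then yields (3) on $[0,\infty)$. Since $V$ vanishes at $-\infty$, the wave $x\mapsto V(-x)$ is a steady shock. ∎

### 3.4 Solitary waves at moderate speeds

We complement these results by a variational argument. It combines the mountain pass setting of [SW97] with the monotonicity trick of Struwe [Str88] and the strong-force estimate of Gordon [Gor75]. Let

$$\mathcal Q(V)=\sum_{z\in\Lambda_+}\int D^2\Phi(z)[A_zV,A_zV],\qquad c_{\rm s}^2=\sup_{\|V\|_2=1}\mathcal Q(V).$$

By Plancherel's theorem, $c_{\rm s}\geq0$ is the supremum of the phase speeds of linear waves in the direction $n$.

**Theorem 11** (almost all supersonic speeds). *Let $m\ge2$. For every $n$ and almost every $c>c_{\rm s}$ there exists a solitary wave.*

*Proof.* *The functional.* For $V\in L^2$, the function $A_zV$ is continuous, vanishes at infinity, and is bounded by $|z|^{1/2}\|V\|_2$. The set $\Omega$ of all $V\in L^2$ for which no $R_z$ has a zero is therefore open. On $\Omega$ we define

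$$\mathcal J_\sigma(V)=\tfrac12\sigma\|V\|_2^2-\mathcal P(V),\qquad\mathcal P(V)=\sum_z\int\Phi_z(A_zV).$$

This functional has a locally Lipschitz derivative. Its nonzero critical points solve (2), and by (7) they are solitary waves. We claim that

$$\|V\|_2\le C,\ \ \mathcal P(V)\le C\quad\Longrightarrow\quad|R_z|\ge\kappa(C)\,|z|\ \text{ for all }z. \tag{17}$$

Only finitely many $z$ need an argument. For these, and for small $r_1$, we have

$$\Phi_z(r)\ge\tfrac12|z+r|^{-2}\mathbf 1_{\{|z+r|<r_1\}}-C|r|^2 .$$

So $|R_z|^{-2}$ has bounded integral over $\{|R_z|<r_1\}$. Since $\|R_z'\|_2\le2\|V\|_2$, the same holds for $|R_z'|/|R_z|$, and this bounds $\ln|R_z|$ from below.

*The mountain pass.* Let $\sigma$ vary in a compact subinterval of $(c_{\rm s}^2,\infty)$. Near zero we have $\mathcal P(V)=\frac12\mathcal Q(V)+o(\|V\|_2^2)$, and hence $\mathcal J_\sigma(V)\ge\kappa\|V\|_2^2$.

Take $V_0$ from the proof of Theorem 7. Then $\theta V_0\in\Omega$ for $0\le\theta<1$, and (17) shows that $\mathcal P(\theta V_0)\to\infty$ as $\theta\to1$. We fix $\theta$ with $\mathcal J_\sigma(\theta V_0)<0$ for all $\sigma$ under consideration. The minimax level $\ell(\sigma)$ over paths in $\Omega$ from $0$ to $\theta V_0$ is positive and nondecreasing, and thus differentiable almost everywhere.

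*A bounded Palais–Smale sequence.* Let $\sigma$ be a point of differentiability, and write $\ell=\ell(\sigma)$ and $B=\ell'(\sigma)+1$. For small $\delta>0$ there is a path on which $\mathcal J_\sigma\le\mathcal J_{\sigma+\delta}\le\ell+B\delta$. Its points with $\mathcal J_\sigma\ge\ell-\delta$ satisfy $\|V\|_2^2\le2B+2$.

Suppose that for some $0<\beta<\min\{1,\ell\}$ we had $\|\mathcal J_\sigma'\|_2\ge\beta$ whenever $|\mathcal J_\sigma-\ell|\le\beta$ and $\|V\|_2\le\sqrt{2B+2}+1$. Consider the flow

$$\dot V=-\chi(\mathcal J_\sigma)\,\mathcal J_\sigma'/\max\{1,\|\mathcal J_\sigma'\|_2\},$$

where the cutoff $\chi$ vanishes below $\ell-\beta$ and equals one above $\ell-\beta/2$. It fixes the endpoints of the path, and by (17) it does not leave $\Omega$. For small $\delta$, the deformed path at time one lies at or below the level $\max\{\ell-\delta,\ \ell-\beta/2,\ \ell+B\delta-\beta^2\}<\ell$, which is impossible. Hence there is a bounded sequence with $\mathcal J_\sigma(V_l)\to\ell$ and $\mathcal J_\sigma'(V_l)\to0$.

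*Passage to the limit.* If $\|A_zV_l\|_\infty\to0$ for every $z$, then dominated convergence gives $\sigma\|V_l\|_2^2=\mathcal Q(V_l)+o(1)$. This forces $V_l\to0$ and contradicts $\ell>0$. After translations and along a subsequence, we therefore have $|A_zV_l(0)|\ge\kappa$ for some $z$, and $V_l$ converges weakly to some $V\neq0$. Each $A_zV_l$ converges locally uniformly, so (17) ensures $V\in\Omega$. Testing with compactly supported functions and using (7), we obtain $\mathcal J_\sigma'(V)=0$. ∎

### 3.5 On the remaining questions

Theorem 10 shows that Newton's equations admit compressive, heat-producing shocks of constant width. It does not show that the state behind the front converges to a periodic wave train, and this state is not a thermal equilibrium. We make no claim about stability, so the relation to the shocks observed in [HS79] remains to be clarified. It is also open whether the null sets in Theorems 10 and 11 can be removed, and whether steady shocks exist for $d=2$, where the three independent vectors of Lemma 8 are not available.
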